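\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,tcolorbox,hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\T}{\mathsf T}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\pE}{\widetilde{\mathbb E}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Robust Covariance Estimation:\\ Computational Barriers Beyond Sub-Gaussian Tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
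A covariance matrix can be estimated with dimension-free error under adversarial corruption once four moments of the marginals are controlled. For sub-Gaussian data this can be done in polynomial time, using sum-of-squares certificates for the moments. We show that the sub-Gaussian tail exponent is the exact threshold for such certificates. For every $\alpha<2$ there are distributions with marginal tails $\exp(-ct^\alpha)$ whose fourth moments cannot be certified up to any constant. Under the Exponential Time Hypothesis, no polynomial-time algorithm can tell these distributions from ones in which a rare event carries nearly half of the variance in some direction. For sub-exponential tails we prove that estimation itself is intractable. Under the gap version of the same hypothesis, no polynomial-time estimator has relative error $1/5$, however small the corruption level and however many samples are available.
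\end{abstract}

\section{Introduction}

The statistical limits of robust covariance estimation are now well understood. After work on contaminated elliptical models \cite{CGR} and on heavy tails \cite{MZ}, Abdalla and Zhivotovskiy \cite{AZ} found the optimal rate in the operator norm; see also Oliveira and Rico \cite{OR}. Let $X$ be a centered random vector in $\R^d$ with covariance $\Sigma$, and suppose that $\|\langle X,v\rangle\|_{L_p}\le\kappa(p)\|\langle X,v\rangle\|_{L_2}$ for all $v$ and some $p\ge4$. From a large enough number $n$ of observations, an $\eta$-fraction of them corrupted, their estimator achieves
\begin{equation}\label{eq:AZ}
\|\widehat\Sigma-\Sigma\|\le C\|\Sigma\|\left(\sqrt{\frac{\operatorname{Tr}(\Sigma)/\|\Sigma\|+\log(1/\delta)}{n}}+\kappa(p)^2\eta^{1-2/p}\right)
\end{equation}
with probability $1-\delta$, where $C$ is independent of the dimension. The estimator involves an optimization over all directions, and its computation was left open.

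Efficient robust estimators go back to \cite{DKKLMS,LRV}. For nonparametric classes, the main method requires the moment bound to have a \emph{sum-of-squares certificate} \cite{KSS}. Diakonikolas, Hopkins, Pensia and Tiegel \cite{DHPT} proved that every sub-Gaussian distribution has one. This gives the error $O(\eta^{1-2/p})$ in polynomial time for each fixed $p$. They asked whether certificates also exist for sub-exponential distributions, and Storozhenko \cite{Sto} recently showed that they do in the log-concave case. Under a fourth moment assumption alone, Hopkins and Tiegel \cite{HT} obtained certificates that lose a factor $d^{1/8}$ in $\kappa(4)$.

We address two questions left by these results.
\begin{itemize}
\item How far can the sub-Gaussian assumption be relaxed before the certificates disappear?
\item Can an efficient estimator attain \eqref{eq:AZ}, or any bound that vanishes with $\eta$, without certifying anything?
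\end{itemize}

For $\alpha\in[1,2]$, let $\cP_\alpha$ be the class of centered random vectors, of any dimension, such that
\[
I\preceq\Sigma\preceq3I\qquad\text{and}\qquad\|\langle X,v\rangle\|_{L_q}\le2q^{1/\alpha}\|v\|\quad\text{for all }v\text{ and all }q\ge2 .
\]
Their marginals have tails $\exp(-ct^\alpha)$, and \eqref{eq:AZ} applies with $\kappa(p)=2p^{1/\alpha}$. Thus $\cP_2$ is a sub-Gaussian class and $\cP_1$ a sub-exponential one. A \emph{certificate of degree $\ell$ with constant $K$} is an identity
\[
K\|v\|^4-\E\langle X,v\rangle^4=\sum\nolimits_i s_i(v)^2+h(v)(\|v\|^2-1),
\]
where $s_i$ and $h$ are polynomials and each term on the right has degree at most $\ell$.

Our algorithms are randomized. They may draw any number of samples and read them to any precision, at unit cost per bit. We use the randomized forms of two standard hypotheses. The \emph{Exponential Time Hypothesis} (ETH) \cite{IPZ} says that, for some $c_0>0$, 3-SAT with $n$ variables cannot be decided in time $2^{c_0n}$. \emph{Gap-ETH} \cite{Din16,MR} says that, for some $c_0,\varepsilon_0\in(0,1)$, the following cannot be done in time $2^{c_0n}$: given a 3-CNF formula with at most $n$ variables and at most $n$ clauses, distinguish the case where it is satisfiable from the case where every assignment violates at least $\varepsilon_0n$ clauses.

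\begin{theorem}[The threshold for certification]\label{thm:cert}
Fix any $\alpha\in[1,2)$.
\begin{enumerate}
\item[(a)] For every $K$ there is $a>0$ such that, for infinitely many $d$, some $X\in\cP_\alpha$ in $\R^d$ has no certificate of degree $(\log d)^a$ with constant $K$.
\item[(b)] Assume ETH. For every $\eta\in(0,1)$ there are $a,C>0$ such that no algorithm running in time $\exp((\log d)^{1+a})$ distinguishes the following cases with probability $2/3$, given independent copies of $X$:
\begin{enumerate}
\item[(i)] $X\in\cP_\alpha$;
\item[(ii)] $X$ is centered, $\|\langle X,w\rangle\|_{L_8}\le C\|w\|$ for all $w$, and there are a unit vector $v$ and an event $\cG$ with $\Pr(\cG)\ge1-\eta$ such that
\[
\E\langle X,v\rangle^2\ge1.9\qquad\text{and}\qquad\E[\langle X,v\rangle^2\mid\cG]\le1.1 .
\]
\end{enumerate}
\end{enumerate}
\end{theorem}

Part (a) is unconditional. Both parts are false for $\alpha=2$ by \cite{DHPT}, so the range of $\alpha$ is optimal. In particular, the question about sub-exponential distributions has a negative answer. Part (b) says that one cannot efficiently verify that deleting a few observations leaves the covariance nearly unchanged, even for uncorrupted and almost sub-Gaussian data.

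An estimator does not have to verify anything, so Theorem \ref{thm:cert} does not settle the second question. A reduction to estimation must produce a corrupted light-tailed distribution in \emph{both} of its cases. Our second result does this for sub-exponential tails.

\begin{theorem}[Hardness of estimation]\label{thm:est}
Assume Gap-ETH and fix any $\eta\in(0,1)$. No algorithm running in time polynomial in $d$ has the following property. For every $X\in\cP_1$ with law $P_X$ and every probability measure $P'$, given independent samples from $(1-\eta)P_X+\eta P'$, it returns $\widehat\Sigma$ such that, with probability at least $2/3$,
\[
\|\widehat\Sigma-\Sigma\|\le\|\Sigma\|/5 .
\]
\end{theorem}

By \eqref{eq:AZ}, the statistically achievable relative error on this class is $O(\eta\log^2(1/\eta))$. The closest earlier lower bounds are the following.
\begin{itemize}
\item \textbf{Certification:} Barak, Brand\~ao, Harrow, Kelner, Steurer and Zhou \cite{BBHKSZ} showed that the largest fourth moment is hard to approximate under ETH, with no assumption on the tails. Under the small-set expansion hypothesis, Hopkins and Li \cite{HL} obtained hardness with any fixed number of sub-Gaussian moments. Theorem \ref{thm:cert} controls all moments, and \cite{DHPT} shows that this distinction can change the answer.
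\item \textbf{Estimation:} Hopkins and Li \cite{HL} also reduced a nonstandard ``unique'' version of small-set expansion to robust mean estimation for resilient distributions. The statistical query and low-degree bounds of \cite{DKS,CHKRT} concern restricted algorithms and limited sample sizes. Theorem \ref{thm:est} covers all polynomial-time algorithms and holds already in Huber's contamination model.
\end{itemize}

\begin{remark}
We do not know whether Theorem \ref{thm:est} holds for $\cP_\alpha$ with $1<\alpha<2$. In that range we prove hardness of certification only.
\end{remark}

\paragraph{Technical overview.} We encode an assignment for $N$ constraints by a tensor power of order $m\ll N$ of its indicator vector. The constraints then define a subspace $W$ of a space of dimension much smaller than $2^N$. This encoding, and the collision, uniformity and swap tests behind Section \ref{sec:subspace}, come from the theory of unentangled quantum proofs \cite{ABDFS,CD,HM}. Their link with fourth moments is due to \cite{BBHKSZ}, and their use for sum-of-squares lower bounds to \cite{HNW}.

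Our distributions are Gaussian mixtures. The conditional variance in a direction $v\in W$ is obtained by contracting $v$ with Gaussian tensors, which we call \emph{probes}. If $v$ encodes a solution, this variance contains a product of squared Gaussians, whose mean is carried by a rare event. If there is no approximate solution, the variance is concentrated for every $v$.

The main work is to control moments of very high order. For Theorem \ref{thm:cert} we discard the rare probes of large injective norm and prove a contraction inequality with no loss exponential in the order of the probe. For Theorem \ref{thm:est} we isolate a solution in a robust sense. The directions that encode approximate solutions are then handled by spreading each probe over many orders and choosing the probes at random.

\paragraph{Structure of the paper.} Section \ref{sec:subspace} introduces $W$ and proves the estimate used in both theorems. Sections \ref{sec:cert} and \ref{sec:est} prove Theorems \ref{thm:cert} and \ref{thm:est}. Section \ref{sec:opt} discusses optimality.

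\paragraph{Notation.} We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor and for the operator norm of a linear map. For a random vector $\Xi$, $\|\Xi\|_{L_q}$ is the $L_q$ norm of $\|\Xi\|$. If $\Xi$ is centered Gaussian, then $\|\Xi\|_{L_q}\le\sqrt q\,\|\Xi\|_{L_2}$ for $q\ge2$, and $\E\|\Xi\|^4\le3(\E\|\Xi\|^2)^2$. The symbol $\lesssim$ hides an absolute constant, and $|z|$ is the Hamming weight of a Boolean vector. The factors of a tensor product are called \emph{positions}. We write $y^\T v$ for the contraction of $v$ with a tensor $y$ on the positions of $y$. Operators act as the identity on positions that are not mentioned.

\section{A subspace of symmetric tensors}\label{sec:subspace}

\subsection{Systems and labels}

A \emph{system} is a list of $N$ constraints on Boolean variables. Each constraint involves exactly three variables, and each variable occurs in at most $\Delta$ constraints. A shorter constraint is padded with fresh variables that it requires to be zero. For $c\in(0,1]$, the system is \emph{$c$-rigid} if one of the following holds:
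\begin{itemize}
\item every assignment violates at least $cN$ constraints;
\item there is a solution $z^*$, and every assignment $z$ violates at least $c|z-z^*|$ constraints.
\end{itemize}

A \emph{label} $(i,a)\in\cL=[N]\times\{0,1\}^3$ proposes the values $a$ for the variables of constraint $i$, which is called its \emph{site}. Two labels \emph{conflict} if they give different values to some variable. A label conflicts with itself if it violates its constraint. Each label has at most $24\Delta$ conflicts, and distinct labels at the same site conflict. Let $\Gamma(F)$ be the set of labels that conflict with some label of $F$.

A \emph{labeling} is a set $x\subset\cL$ with one label at each site. An assignment $z$ defines a labeling $x(z)$. For a rigid system, put $x^*=\emptyset$ in the first case above and $x^*=x(z^*)$ in the second. Labels outside $x^*$ are called \emph{wrong}. Every labeling satisfies
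\begin{equation}\label{eq:rigid}
|x\setminus x^*|\le(2\Delta/c)\,|x\cap\Gamma(x)| .
\end{equation}
Indeed, let $s=|x\cap\Gamma(x)|$. The other labels of $x$ extend to an assignment $z$ that violates at most $s$ constraints. In the first case $N\le s/c$. In the second, $|z-z^*|\le s/c$, so $x$ and $x^*$ differ on at most $s+\Delta s/c$ sites.

\subsection{The subspace}

Let $V=\R^{\cL}$, let $e\in V$ be the unit vector with equal positive coordinates, and let $\mathbf 1_i$ be the indicator of the labels at site $i$. Define
\[
U=\{u\in V:\ \langle\mathbf 1_i,u\rangle=\sqrt{8/N}\,\langle e,u\rangle\text{ for all }i\}.
\]
Equivalently, $\langle\mathbf 1_i,u\rangle$ does not depend on $i$. For a labeling $x$, let $u_x$ be its indicator divided by $\sqrt N$. This is a unit vector in $U$, and $\langle e,u_x\rangle=1/\sqrt8$.

For a finite set $G$ of positions, let $W_G$ be the space of symmetric tensors in $U^{\otimes G}$ whose entries vanish whenever two distinct positions carry conflicting labels. If $G'\subset G$, then $W_G\subset W_{G'}\otimes V^{\otimes(G\setminus G')}$. We state our estimates on $W_G\otimes\cK$, where $\cK$ is an arbitrary Euclidean space. They therefore remain applicable after linear maps have been applied to other positions.

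For a unit tensor $v$, commuting orthogonal projections define a probability distribution through the squared norms of the projections of $v$. We use two kinds. \emph{Reading} a position uses the coordinate projections of $V$ and returns a label. \emph{Testing} a position uses $ee^\T$ and $I-ee^\T$ and returns a success or a failure. For $v\in W_G\otimes\cK$, the labels read on $G$ are exchangeable and no two of them conflict. The results of tests are also exchangeable. We write $\nu_G(F)$ for the fraction of positions of $G$ whose label lies in $F$. Let $\Theta_D$ be the projection onto the event that at least $|D|/32$ of the tests on $D$ succeed.

The next lemma says that a tensor which is far from the solution is almost orthogonal to every tensor that splits off many positions.

\begin{lemma}\label{lem:flat}
There is an absolute constant $C_0$ with the following property. Consider a $c$-rigid system, let $\mu,\delta\in(0,1)$, and put $\tau=c\mu^2\delta/(C_0\Delta^2)$. Let $A,B,D$ be disjoint sets of positions with
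\[
\mu N\le|B|=m\le N,\qquad|D|\ge m,\qquad|A|=r\le\min\{m,\tau N/8\}.
\]
Let $\Pi$ be a coordinate projection on $B$ that retains only outcomes with $\nu_B(\cL\setminus x^*)>\delta$. Then, for all $v\in W_{A\cup B\cup D}\otimes\cK$ and $y\in V^{\otimes A}$,
\[
\|y^\T\Theta_D\Pi v\|\le2\exp(-\tau^2r/16)\,\|y\|\,\|v\| .
\]
\end{lemma}

\begin{proof}
Assume that $\|v\|=\|y\|=1$, and put $p=\exp(-\tau^2r/2)$.

\emph{Step 1: exchangeable bits.} Let $(\xi_s)$ be exchangeable bits indexed by a disjoint union $A\cup G$ with $|G|\ge r$, and let $\bar\xi_A,\bar\xi_G$ be the two averages. Match $A$ with $r$ random elements of $G$ and swap each pair independently with probability $1/2$. Jensen's inequality and the usual bound for random signs give
\[
\E\exp(t(\bar\xi_A-\bar\xi_G))\le\exp(t^2/(2r)),\qquad t\in\R .
\]
Hence $\bar\xi_A-\bar\xi_G$ exceeds $\tau$ with probability at most $p$. The same holds for its negative and, by Jensen's inequality, for their conditional expectations.

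\emph{Step 2: the conditional law of a label.} Read $B$, test $D$, and call the outcome $\omega$. Let $b_\omega$ be the set of labels read on $B$. Project $v$ onto this outcome, normalize, and view the result as a matrix whose rows are indexed by one position of $A$. Let $\sigma_\omega$ be this matrix times its transpose. It is positive semi-definite, has trace one, and its range lies in $U$. Its diagonal $\pi_\omega$ is the conditional law of a label on $A$. The number $\beta_\omega=e^\T\sigma_\omega e$ is the conditional probability that a test on $A$ succeeds. For every site $i$,
\begin{equation}\label{eq:site}
8\beta_\omega/N=\mathbf 1_i^\T\sigma_\omega\mathbf 1_i\le64\max\nolimits_a\pi_\omega(i,a).
\end{equation}
Let $x_\omega$ be a labeling that picks a most likely label at each site.

For a fixed set $F\subset\cL$ we claim the following.
\begin{enumerate}
\item[(1)] Except with probability $p$, if at least $|D|/32$ tests on $D$ succeed, then each label of $x_\omega$ has $\pi_\omega$-mass at least $1/(512N)$.
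\item[(2)] Except with probability $4p$, both $\nu_A(F)$ and $\pi_\omega(F)$ are within $\tau$ of $\nu_B(F)$.
\item[(3)] Except with probability $p$, we have $\pi_\omega(F)\le9|F\cap b_\omega|/m+2\tau$.
\end{enumerate}
For (1), Step 1 applied to the tests on $A\cup D$ gives $\beta_\omega\ge1/32-\tau\ge1/64$, and we use \eqref{eq:site}. For (2), apply Step 1 to the indicators of $F$ on $A\cup B$.

For (3), suppose that $(i,a)\in b_\omega$. The other labels at site $i$ then have mass zero, so $\pi_\omega(i,a)=\mathbf 1_i^\T\sigma_\omega\mathbf 1_i\le8/N$. Thus $\pi_\omega(F\cap b_\omega)\le8|F\cap b_\omega|/m$. The same argument, after reading one more position, shows that two given positions of $A$ carry the same label with conditional probability at most $8/N$. Let $\xi_s$ indicate that the label at position $s$ lies in $F$ and occurs nowhere else on $A\cup B$. Then
\[
\pi_\omega(F\setminus b_\omega)\le\E[\bar\xi_A\mid\omega]+8r/N\qquad\text{and}\qquad\bar\xi_B\le|F\cap b_\omega|/m .
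\]
Step 1 now gives (3).

\emph{Step 3: two independent copies.} Perform the experiment twice, reading $A$ as well, and use primes for the second copy. Let $\mathcal A$ be the event that both copies are retained by $\Theta_D\Pi$ and that $\nu_{A'}(\Gamma(b_\omega))=0$. We show that $\Pr(\mathcal A)\le12p$.

Write $x=x_\omega$, $x'=x_{\omega'}$ and $F'=\Gamma(x')\cup(x'\setminus x^*)$. We apply (1) to both copies, and (2) to the second copy with $F=\Gamma(b_\omega)$. To the first copy we apply (2) with $F'$, and (3) with both $\Gamma(x')$ and $F'$. Each set is independent of the copy to which it is applied, so the exceptional events have total probability at most $12p$.

Suppose that $\mathcal A$ occurs and no exceptional event does. Then $\pi_{\omega'}(\Gamma(b_\omega))\le2\tau$, so $|x'\cap\Gamma(b_\omega)|\lesssim\tau N$ by (1). The bound on the number of conflicts gives $|b_\omega\cap\Gamma(x')|\lesssim\Delta\tau N$. By (3) and (1),
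\[
\pi_\omega(\Gamma(x'))\lesssim\Delta\tau/\mu\qquad\text{and}\qquad|x\cap\Gamma(x')|\lesssim\Delta\tau N/\mu .
\]
Every label outside $x'$ belongs to $\Gamma(x')$. Hence $|x'\setminus x|=|x\setminus x'|\le|x\cap\Gamma(x')|$, and so $|x'\cap\Gamma(x')|\le2|x\cap\Gamma(x')|$. By \eqref{eq:rigid}, $|x'\setminus x^*|\lesssim\Delta^2\tau N/(c\mu)$. Since $F'$ contains every wrong label, (2) and (3) give
\[
\nu_B(\cL\setminus x^*)\le\pi_\omega(F')+\tau\lesssim\Delta^2\tau/(c\mu^2)=\delta/C_0 .
\]
For large $C_0$ this contradicts the choice of $\Pi$.

\emph{Step 4: the swap.} View $w=\Theta_D\Pi v$ as a matrix with rows indexed by the labels on $A$. Let $S$ exchange the positions $A$ between the two factors of $w\otimes w$. Then
\[
\|y^\T w\|^4\le\operatorname{Tr}\big((ww^\T)^2\big)=\langle w\otimes w,S(w\otimes w)\rangle .
\]
The entries of $S(w\otimes w)$ vanish whenever a label on $A'$ conflicts with a label on $B$. The part of $w\otimes w$ with no such conflict has squared norm $\Pr(\mathcal A)$. By the Cauchy--Schwarz inequality, $\|y^\T w\|^4\le\sqrt{12p}$, which proves the lemma.
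\end{proof}

\subsection{The distributions}\label{sec:template}

Both constructions use disjoint sets of positions $B,G_1,\dots,G_L$, with $M$ positions in total. Let $\Sym^s$ denote the symmetric tensors in $V^{\otimes s}$, and put
\[
\mathcal H=\Sym^{|B|}\otimes\Sym^{|G_1|}\otimes\dots\otimes\Sym^{|G_L|},\qquad d=\dim\mathcal H .
\]
Let $P$ be the orthogonal projection of $\mathcal H$ onto $W=W_{B\cup G_1\cup\dots\cup G_L}$. For a labeling $x$, put $\psi_x=u_x^{\otimes M}$. If $z$ is a solution, then $\psi_{x(z)}\in W$.

Given a random positive semi-definite operator $Q$ on $\mathcal H$, we let $X$ have the conditional law $\mathcal N(0,I+PQP)$. If $\E Q\preceq I$, then $I\preceq\Sigma\preceq2I$. For every $q\ge2$,
\begin{equation}\label{eq:mixture}
\|\langle X,v\rangle\|_{L_q}\le\sqrt q\,\Big(1+\sup_{w\in W,\ \|w\|\le1}\|Q^{1/2}w\|_{L_q}^2\Big)^{1/2}\|v\| .
\end{equation}

These distributions can be simulated from the system. A symmetric tensor of order $M$ has at most $d$ distinct entries, and $W$ is defined by $\operatorname{poly}(d)$ linear equations in them with coefficients $0,\pm1$. Thus $P$ can be computed to $s$ bits in time $\operatorname{poly}(d,s)$. The operators $Q$ below are computed from Gaussian tensors by linear algebra, apart from one indicator discussed in Section \ref{sec:partb}. For covariances bounded below by $I$, the total variation distance between centered Gaussians is at most a constant times the Frobenius distance of the covariances. So the first $s$ bits of each coordinate of $X$ can be sampled with total variation error $2^{-s}$, in time polynomial in $d$, $s$ and the size of the Gaussian tensors. We ignore this negligible error below.

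\section{Proof of Theorem \ref{thm:cert}}\label{sec:cert}

\subsection{A contraction inequality}

Lemma \ref{lem:flat} will control moments up to a large power of $N$. For higher moments we use symmetry alone. For $x\in(\R^n)^{\otimes r}$, let $\|x\|_{\inj}$ be the maximum modulus of the associated multilinear form on $r$ unit vectors of $\mathbb C^n$.

\begin{lemma}\label{lem:contract}
Let $64r^2\le m\le n$, and put $a=4r\sqrt{n/m}$ and $b=4r/\sqrt m$. For every $x\in(\R^n)^{\otimes r}$, every symmetric unit tensor $v\in(\R^n)^{\otimes(m+r)}$ and every integer $j\ge0$,
\[
\|x^\T v\|\le4a^j\|x\|_{\inj}+8b^j\|x\| .
\]
\end{lemma}

\begin{proof}
Symmetrizing $x$ preserves $x^\T v$ and increases neither norm, so assume that $x$ is symmetric. Let $z$ be a standard complex Gaussian vector in $\mathbb C^n$. For a symmetric tensor $w$ of order $s$, the polynomial $w(z)=w(z,\dots,z)$ satisfies $\E|w(z)|^2=s!\|w\|^2$. The product $x(z)w(z)$ corresponds to the symmetrization of $x\otimes w$. Therefore
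\[
\|x^\T v\|^2\le\sup_w\frac{\E|x(z)w(z)|^2}{(m+r)!},
\]
where $w$ ranges over symmetric unit tensors of order $m$.

Janson's inequality \cite{Jan} states that $\|f\|_{L_s}\le(s/2)^{m/2}\|f\|_{L_2}$ for $s\ge2$ and every homogeneous holomorphic polynomial $f(z)$ of degree $m$. Together with H\"older's inequality with exponent $p=m/r$, it gives
\begin{equation}\label{eq:holder}
\|x^\T v\|^2\le m^{-r}\Big(\frac p{p-1}\Big)^m\|x(z)\|_{L_{2p}}^2\le m^{-r}\exp(r+2r^2/m)\,\|x(z)\|_{L_{2p}}^2 .
\end{equation}

Let $x(\xi^i,\cdot)$ be the tensor obtained by inserting $\xi$ in $i$ arguments. We have $\E\|x(z^i,\cdot)\|^2=i!\|x\|^2$. By Markov's inequality, the set
\[
S=\{\xi:\ \|\xi\|\le2\sqrt n,\ \ \|x(\xi^i,\cdot)\|\le2^{i+1}\sqrt{i!}\,\|x\|\text{ for }0\le i\le r\}
\]
has Gaussian measure at least $1/2$. Let $t$ be the distance from $z$ to $S$. Gaussian isoperimetry gives $\Pr(t>s)\le\exp(-s^2)$, so $\|t\|_{L_{2m}}\le R:=(m!)^{1/(2m)}$. Expanding around a nearest point of $S$,
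\[
|x(z)|\le\sum_{i=0}^r\binom ri t^{r-i}\min\big\{(2\sqrt n)^i\|x\|_{\inj},\ 2^{i+1}\sqrt{i!}\,\|x\|\big\}.
\]
Since $2pr=2m$ and $R\ge\sqrt m/2$, we obtain
\[
\|x(z)\|_{L_{2p}}\le R^r\sum_{i=0}^r\min\{a^i\|x\|_{\inj},\,2b^i\|x\|\}\le R^r\big(2a^j\|x\|_{\inj}+4b^j\|x\|\big),
\]
where we used $a\ge2$ and $b\le1/2$. Finally, $m!\le m^{m+1}\exp(1-m)$ implies
\[
m^{-r}\exp(r+2r^2/m)R^{2r}\le\exp\big(2r^2/m+r(1+\log m)/m\big)\le4 .
\]
Substituting in \eqref{eq:holder} proves the claim.
\end{proof}

\subsection{The construction and its moments}

Fix $\alpha\in[1,2)$, an integer $k\ge1$, and constants $c,\Delta$. Throughout, $N$ is large in terms of these.

\begin{tcolorbox}
The distribution in Theorem \ref{thm:cert}
\begin{enumerate}
\item Set $\gamma=(1/\alpha-1/2)/(25k)$, $m=\lceil N^{1-\gamma}\rceil$ and $r=\lceil N^{5\gamma}\rceil$.
\item Take $|B|=m$ and $G_j=A_j\cup D_j$ for $j\le k$, where $|A_j|=r$ and $|D_j|=m$.
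\item With independent standard Gaussian tensors $g_j\in V^{\otimes A_j}$, define on $\Sym^{m+r}$ the probes
\[
L_j=\ind{\|g_j\|_{\inj}\le N}\,\Theta_{D_j}\,g_j^\T .
\]
\item Put $Q=I\otimes L_1^\T L_1\otimes\dots\otimes L_k^\T L_k$ and define $X$ as in Section \ref{sec:template}.
\end{enumerate}
\end{tcolorbox}

Here $\gamma\le1/50$, $\E Q\preceq I$, $M\le(2k+1)m$ and $\log d\le N^{1-\gamma/2}$. The unit sphere of $\mathbb C^{8N}$ has a $1/(2r)$-net of size $(5r)^{16N}$, and $\|g_j\|_{\inj}$ is at most twice the maximum over $r$-tuples from this net. A union bound gives
\begin{equation}\label{eq:inj}
\Pr(\|g_j\|_{\inj}>N)\le4(5r)^{16Nr}\exp(-N^2/16)\le\exp(-N).
\end{equation}

\begin{proposition}\label{prop:light}
If every assignment violates at least $cN$ constraints, then $X\in\cP_\alpha$.
\end{proposition}

\begin{proof}
We claim that every unit $v\in W_{B\cup G_j}\otimes\cK$ satisfies
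\begin{equation}\label{eq:oneprobe}
\|L_jv\|_{L_q}\le q^{10\gamma}\qquad\text{for all }q\ge2 .
\end{equation}
Let $f(g)=\|\Theta_{D_j}g^\T v\|$. This is a seminorm, and $\E f(g_j)^2\le1$.

First let $q\le N^{2/\gamma}$. Apply Lemma \ref{lem:flat} with $\mu=N^{-\gamma}$, $\delta=1/2$ and $\Pi=I$, which is allowed since all labels are wrong. The quantity $\tau^2r$ has order $N^\gamma$, so $f$ is Lipschitz with constant $\exp(-N^{\gamma/2})$. Gaussian concentration gives $\|f(g_j)\|_{L_q}\le1+o(1)\le2^{10\gamma}$.

Now let $q>N^{2/\gamma}$. By \eqref{eq:inj} and Markov's inequality, the set $S=\{g:f(g)\le3,\ \|g\|_{\inj}\le N\}$ has Gaussian measure at least $1/2$. Let $x$ be the difference between $g_j$ and its nearest point in $S$. Isoperimetry gives $\|x\|_{L_q}\le\sqrt q$. Moreover, $\|x\|_{\inj}\le2N$ whenever $\|g_j\|_{\inj}\le N$.

We use Lemma \ref{lem:contract} with $n=8N$. It bounds an operator norm, so it remains valid after tensoring with $\cK$. Our parameters give $a\le N^{6\gamma}$ and $b\le N^{-1/3}$. Hence, for every integer $i\ge0$,
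\[
\|L_jv\|_{L_q}\le3+8N^{1+6\gamma i}+8N^{-i/3}\sqrt q .
\]
With $i=\lceil3\log q/(2\log N)\rceil$, the right side is at most $N^2q^{9\gamma}\le q^{10\gamma}$. This proves \eqref{eq:oneprobe}.

Apply \eqref{eq:oneprobe} to the probes in turn, conditioning on the previous ones. For every unit $w\in W$ we get $\|Q^{1/2}w\|_{L_q}=\|L_k\cdots L_1w\|_{L_q}\le q^{10k\gamma}\le q^{1/\alpha-1/2}$. The proposition follows from \eqref{eq:mixture}.
\end{proof}

For any system and any labeling $x$, the variables $Z_j=\langle g_j,u_x^{\otimes r}\rangle$ are independent standard Gaussians, and
\begin{equation}\label{eq:Y}
Y_x:=\psi_x^\T Q\psi_x=\Pr\big(\mathrm{Bin}(m,1/8)\ge m/32\big)^k\prod_{j=1}^kZ_j^2\,\ind{\|g_j\|_{\inj}\le N}.
\end{equation}
By rotation invariance, the law of $Y_x$ does not depend on $x$. By \eqref{eq:inj}, $\E Y_x\to1$ and $\E Y_x^2\to3^k$ as $N\to\infty$.

\subsection{Proof of part (a)}

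We use the following result of Grigoriev \cite{Gri} and Schoenebeck \cite{Sch}. There are constants $c,\Delta$ and arbitrarily large systems of parity constraints such that every assignment violates at least $cN$ constraints, and yet there is a linear functional $\pE$ on the functions of $z$ of degree at most $cN$ with
\[
\pE1=1,\qquad\pE f^2\ge0,\qquad\pE\big[h\cdot\ind{z\text{ violates constraint }i}\big]=0
\]
for all $i$, all $f$ of degree at most $cN/2$ and all $h$ of degree at most $cN-3$. The result holds with high probability for random systems with a large constant number of constraints per variable. To bound the occurrences, delete the constraints containing a variable that occurs more than $\Delta$ times. Their expected proportion tends to zero as $\Delta$ grows.

Choose $k$ with $2^k>K$ and build $X$ from such a system. By Proposition \ref{prop:light}, $X\in\cP_\alpha$. Put
\[
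F(v)=\E\langle X,v\rangle^4=3\,\E(\|v\|^2+v^\T PQPv)^2,\qquad F_0(v)=3\,\E(\|v\|^2+v^\T Qv)^2 .
\]
Let $\psi(z)=\psi_{x(z)}$. Its coordinates have degree at most $3M$, and $\|\psi(z)\|=1$ for every $z$. By \eqref{eq:Y}, $F_0(\psi(z))$ is a constant, which is at least $2^k$.

Within the symmetric tensors in $U^{\otimes M}$, the space $W$ is the kernel of the restriction to entries that contain a conflict. So $\psi(z)-P\psi(z)$ is a fixed linear image of these entries of $\psi(z)$. Each such entry either vanishes identically or is a multiple of the indicator that some constraint is violated. Since $12M+3\le cN$, it follows that
\[
\pE F(\psi(z))=\pE F_0(\psi(z))\ge2^k>K .
\]
Suppose there is a certificate of degree $\ell\le(\log d)^{\gamma/2}$ with constant $K$. Then $3M\ell\le cN$. Substituting $v=\psi(z)$ and applying $\pE$ gives $\pE F(\psi(z))\le K$, a contradiction. \qed

\subsection{Proof of part (b)}\label{sec:partb}

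The sparsification lemma \cite{IPZ}, the PCP theorem of nearly linear length \cite{Din07} and degree reduction \cite{PY} give the following consequence of ETH. There are constants $c,\Delta$ such that, for every $\theta>0$, no algorithm running in time $\exp(O(N^{1-\theta}))$ distinguishes satisfiable systems from systems in which every assignment violates at least $cN$ constraints.

Choose $k$ with $10(2/\pi)^{k/2}\le\eta$ and build $X$ from the given system. In the unsatisfiable case, (i) holds by Proposition \ref{prop:light}.

If $z$ is a solution, take $x=x(z)$, $v=\psi_x\in W$ and $\cG=\{\prod_j|Z_j|\le1/10\}$. Markov's inequality gives $\Pr(\cG)\ge1-\eta$. By \eqref{eq:Y}, $\E\langle X,v\rangle^2=1+\E Y_x\ge1.9$ and $\E[\langle X,v\rangle^2\mid\cG]\le1.01$. Also, $\|L_jw\|_{L_8}\le\sqrt8\|w\|$ for every $w$, so \eqref{eq:mixture} bounds the eighth moments in terms of $k$. Thus (ii) holds.

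Take $a=\gamma/2$. An algorithm as in the statement runs in time $\exp(N^{1-\gamma^2/4})$. We simulate its samples with the indicators in the $L_j$ omitted. By \eqref{eq:inj}, this changes the law of its input by $o(1)$ in total variation. The Gaussian tensors have $(8N)^r\le\exp(N^{6\gamma})$ entries, so the simulation takes time $\exp(O(N^{1-\gamma^2/4}))$. This contradicts ETH. \qed

\section{Proof of Theorem \ref{thm:est}}\label{sec:est}

In the satisfiable case we must now show that conditioning on a single likely event makes \emph{all} marginals sub-exponential. Different solutions would produce different rare events, so we first isolate one.

\subsection{Isolating a solution}

The next lemma combines hashing \cite{VV}, in the sparse form of \cite{CIKP}, with expander codes \cite{SS}.

\begin{lemma}\label{lem:isolate}
For all $\varepsilon_0,\gamma_0>0$ there are $c,\Delta$ and a randomized polynomial-time map with the following properties for large $n$. It takes a 3-CNF formula with at most $n$ variables and at most $n$ clauses to a system with $n/\Delta\le N\le\Delta n$. If every assignment violates at least $\varepsilon_0n$ clauses, the system is $c$-rigid and unsatisfiable. If the formula is satisfiable, the system is $c$-rigid and satisfiable with probability at least $2^{-\gamma_0n}$.
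\end{lemma}

\begin{proof}
Let $b$ be a large integer, $\gamma=1/b$ and $\delta=2^{-14}\gamma^2$. By adding unused variables and halving $\varepsilon_0$, we may assume that there are exactly $n$ variables and that $b$ divides $n$. The matrices in this proof are over $\mathbb F_2$.

\emph{Short distances.} Take eight independent random partitions of $[n]$ into blocks of size $b$, and let the rows of $H_0$ be the indicators of the blocks. Fix $z$ with $|z|=s\le\delta n$ and reveal the blocks of its $s$ elements one at a time. In one partition, the probability that at least $s/4$ elements land in an already visited block is at most $2^s(2bs/n)^{s/4}$. Otherwise at least $s/2$ elements are alone in their blocks. Since
\[
\sum_{1\le s\le\delta n}\binom ns2^{8s}(2bs/n)^{2s}\le\sum_{s\ge1}(3/16)^s<1/2,
\]
with probability at least $1/2$ we have $|H_0z|\ge|z|/2$ whenever $|z|\le\delta n$.

\emph{Long distances.} Fix an odd integer $q$ with $(1-2\delta)^q\le\gamma/8$. Choose $h\in[2n]$ uniformly. Let $H_1$ have $h$ independent rows, each a sum of $q$ independent random coordinate vectors. If $|z|>\delta n$, a row is orthogonal to $z$ with probability at most $1/2+\gamma/16$. Given $h$, Markov's inequality yields
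\begin{equation}\label{eq:hash}
\Pr(|H_1z|\le\gamma^2n)\le2^{\gamma n}\,\E2^{-|H_1z|/\gamma}\le2^{\gamma n}\big(1/2+\gamma/16+2^{-1/\gamma}\big)^h\le2^{3\gamma n-h}.
\end{equation}

\emph{The map.} Delete a uniformly chosen set of at most $\gamma n$ clauses. Add the equations $H_0z=y_0$ and $H_1z=y_1$ with uniform $y_0,y_1$. At most $\gamma n$ variables now occur more than $(11+2q)/\gamma$ times, and we substitute random values for them. Finally, split each equation into constraints on at most three variables by introducing its partial sums as new variables. If every assignment violates $\varepsilon_0n$ clauses, then every assignment violates at least $(\varepsilon_0-\gamma)n$ of the resulting constraints.

\emph{The satisfiable case.} Let $S_i$ be the set of assignments that violate at most $i\gamma^2n$ clauses. Since $1\le|S_0|\le\dots\le|S_b|\le2^n$, some $i<b$ satisfies $|S_{i+1}|\le2^{\gamma n}|S_i|$. With probability $1/(2n)$ we have $h=\lceil\log_2|S_{i+1}|+4\gamma n\rceil$, and we condition on this.

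Call $z^*\in S_i$ \emph{isolated} if $|H_1(z-z^*)|>\gamma^2n$ for all $z\in S_{i+1}$ with $|z-z^*|>\delta n$. By \eqref{eq:hash}, each $z^*\in S_i$ is isolated with probability at least $1/2$. Isolated points with the same image under $H_1$ are within distance $\delta n$ of each other, so there are at most $2^{\gamma n}$ of them. Hence $y_1=H_1z^*$ for some isolated $z^*$ with probability at least $|S_i|2^{-1-\gamma n-h}\ge2^{-6\gamma n-2}$.

Suppose also that $H_0$ has the property above, that $y_0=H_0z^*$, that the deleted clauses are exactly those violated by $z^*$, and that the substituted values agree with $z^*$. All these events occur together with probability $2^{-O(\gamma\log(1/\gamma))n}$, which is at least $2^{-\gamma_0n}$ for large $b$. Then $z^*$ is a solution.

Before the splitting, every $z$ violates at least $\gamma^2|z-z^*|$ constraints. If $|z-z^*|\le\delta n$, this follows from the property of $H_0$. Otherwise, either $z\notin S_{i+1}$ and it violates more than $\gamma^2n$ of the remaining clauses, or it violates more than $\gamma^2n$ rows of $H_1$. A new variable can differ from its value in the solution only if the constraint it came from contains a changed variable or has a violated piece. All lengths and occurrence counts are bounded, so splitting and padding change the rigidity constant by a bounded factor.
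\end{proof}

\subsection{The construction}

We may assume that $\eta\le1/100$. Let $C_1\ge1$ be the absolute constant of Lemma \ref{lem:probe} below. Choose $k$ with $10(2/\pi)^{k/2}+2k\exp(-k^2/2)\le\eta$, and put
\[
\lambda=k+1+C_1,\qquad q_0=\lambda^{2k},\qquad T=\lceil(10\lambda^k)^{q_0}\rceil,\qquad K_0=(30kC_1\lambda^k)^2q_0 .
\]
We use $L=kT$ probes. This number depends only on $\eta$.

Fix $c$, $\Delta$ and $\mu\in(0,1/2)$. Starting from $r_0=0$ and $\delta_0=1/2$, define the following for $j=1,\dots,L$ in turn.
\begin{itemize}
\item Put $K_j=\lceil K_0\Lambda_1\cdots\Lambda_{j-1}\rceil$, and let $\cS_j$ consist of the next $K_j$ positive integers.
\item For each $l\in\cS_j$ in increasing order, choose $r_l>r_{l-1}$ so large that the factor $2\exp(-\tau^2r_l/16)$ of Lemma \ref{lem:flat}, with $\delta=\delta_{l-1}$, is at most $K_j^{-1/2}$. Then put $\delta_l=1/(128r_l^2K_j)$.
\item Put $R_j=\max_{l\in\cS_j}r_l$ and $\Lambda_j=600k(72/\mu)^{R_j}$.
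\end{itemize}
None of these numbers depends on $N$. We take $N$ large and put $m=\lceil\mu N\rceil$.

We need to add contractions of different orders. Put $\hat e=\sqrt8\,e$, so that $\langle\hat e,u_x\rangle=1$ for every labeling $x$. On $\Sym^m$, let $\Theta$ be $1-m^{-1/4}$ times the projection onto the event that the number of successful tests lies in $[m/16,\,m/8+m^{2/3}]$. Then $\|\Theta u_x^{\otimes m}\|\to1$. For $0\le a\le R_L$, define
\[
E_a=\Theta\,(\hat e^{\otimes a})^\T:\ \Sym^{m+a}\to\Sym^m .
\]
This map sends the subspace with $i$ successes into the subspace with $i-a$ successes. It vanishes unless $m/16\le i\le m/8+2m^{2/3}$. By exchangeability, it multiplies squared norms on this subspace by at most $(1-m^{-1/4})^2(8i/(m+a))^a$. For large $N$ we therefore have
\begin{equation}\label{eq:Ea}
\|E_a\|\le1\qquad\text{and}\qquad E_a=E_a\Theta_D,
\end{equation}
where $D$ is the set of $m+a$ positions on which $E_a$ acts.

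\begin{tcolorbox}
The distribution in Theorem \ref{thm:est}
\begin{enumerate}
\item Take $|B|=m$ and $|G_j|=m+R_j$ for $j\le L$.
\item For $l\in\cS_j$, let $g_l$ be a standard Gaussian tensor on the first $r_l$ positions of $G_j$, all independent. On $\Sym^{m+R_j}$ define
\[
L_j=K_j^{-1/2}\sum_{l\in\cS_j}E_{R_j-r_l}\,g_l^\T,\qquad Q_j=\min\{L_j^\T L_j,\Lambda_j\},
\]
where the minimum is applied to the eigenvalues.
\item Split $[L]$ into consecutive windows $I_1,\dots,I_T$ of length $k$. Choose $J\in[T]$ uniformly and independently.
\item Put $Q=\bigotimes_{j\in I_J}Q_j$ and define $X$ as in Section \ref{sec:template}.
\end{enumerate}
\end{tcolorbox}

By \eqref{eq:Ea} and independence, $\E L_j^\T L_j\preceq I$. Hence $\E Q\preceq I$.

\subsection{Analysis of one probe}

Assume that the system is $c$-rigid. Put $u=u_{x^*}$ if it is satisfiable and $u=0$ otherwise. Define
\[
Z_l=\langle g_l,u^{\otimes r_l}\rangle,\qquad S_{j,s}=K_j^{-1/2}\sum_{l\in\cS_j,\ l<s}Z_l,\qquad S_j=K_j^{-1/2}\sum_{l\in\cS_j}Z_l .
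\]
Let $l_*=\max\cS_L$, and set $\delta_{-1}=1$ and $\delta_{l_*+1}=-1$. For $0\le s\le l_*+1$, let $\Pi_s$ be the coordinate projection on $B$ onto the event
\[
\delta_s<\nu_B(\cL\setminus x^*)\le\delta_{s-1}.
\]
These projections sum to the identity and commute with the probes. A larger $s$ means fewer wrong labels. In the unsatisfiable case $\Pi_0=I$.

\begin{lemma}\label{lem:probe}
Let $\cI$ be a nonempty set of indices, $\Pi=\sum_{s\in\cI}\Pi_s$, and $v\in W_{B\cup G_j}\otimes\cK$. Then
\[
\|\Pi L_jv\|\le\Big(\max_{s\in\cI}|S_{j,s}|+\ind{\min\cI<\max\cS_j}\Big)\|\Pi v\|+\mathcal E,
\]
where $\mathcal E\ge0$ and $\|\mathcal E\|_{L_q}\le C_1\sqrt{q/K_j}\,\|v\|$ for all $q\ge2$.
\end{lemma}

\begin{proof}
Let $\|v\|=1$, $K=K_j$ and $R=R_j$. For $l\in\cS_j$ write $\Pi v=w_l^-+w_l^0+w_l^+$, collecting the terms with $s<l$, $s=l$ and $s>l$. This splits $\Pi L_jv$ into three centered Gaussian vectors
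\[
\Xi^\bullet=K^{-1/2}\sum_{l\in\cS_j}E_{R-r_l}\,g_l^\T w_l^\bullet,\qquad\bullet\in\{-,0,+\}.
\]

\emph{The middle part.} The vectors $w_l^0$ are orthogonal components of $v$, so $\E\|\Xi^0\|^2\le1/K$.

\emph{The far part.} The vector $\Xi^-$ vanishes unless $\min\cI<\max\cS_j$, and $\E\|\Xi^-\|^2\le\|\Pi v\|^2$. By \eqref{eq:Ea}, Lemma \ref{lem:flat} and the choice of $r_l$, we have $\|E_{R-r_l}\,y^\T w_l^-\|\le K^{-1/2}\|y\|$ for all $y$. The Cauchy--Schwarz inequality then shows that $\|\Xi^-\|$ is a $K^{-1/2}$-Lipschitz function of $(g_l)_{l\in\cS_j}$. By Gaussian concentration, the positive part of $\|\Xi^-\|-\|\Pi v\|$ has $L_q$ norm $\lesssim\sqrt{q/K}$.

\emph{The close part.} This part is present only in the satisfiable case. If $y\in U$ has site sums $t$, then $y-t\sqrt N\,u$ has zero site sums and agrees with $y$ on the wrong labels. Its coordinate at a label of $x^*$ is minus the sum of seven wrong coordinates. Therefore
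\[
\|(I-uu^\T)y\|^2\le8\sum\nolimits_{\ell\notin x^*}y_\ell^2 .
\]
Fix a position $i\in G_j$. By exchangeability, the probability that $i$ carries a wrong label while at most $\delta_lm$ positions of $B$ do is at most $(\delta_lm+1)/(m+1)\le2\delta_l$. Writing $(I-uu^\T)_i$ for the projection at position $i$, we get
\begin{equation}\label{eq:close}
\|(I-uu^\T)_i\,w_l^+\|^2\le16\delta_l .
\end{equation}
With $r=r_l$,
\[
E_{R-r}\,g_l^\T w_l^+-Z_lE_Rw_l^+=E_{R-r}(g_l-Z_lu^{\otimes r})^\T w_l^++Z_lE_{R-r}(u^{\otimes r}-\hat e^{\otimes r})^\T w_l^+ .
\]
The two terms on the right are independent and centered. The tensor $g_l-Z_lu^{\otimes r}$ is standard Gaussian on the orthogonal complement of $u^{\otimes r}$. By \eqref{eq:close}, the first term has mean square at most $16r\delta_l$. For the second, use
\[
u^{\otimes r}-\hat e^{\otimes r}=\sum_{i=1}^ru^{\otimes(i-1)}\otimes(u-\hat e)\otimes\hat e^{\otimes(r-i)} .
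\]
The vector $u-\hat e$ is orthogonal to $u$ and has norm $\sqrt7$. In the $i$th summand, the factors $\hat e$ combine with $E_{R-r}$ to give $E_{R-i}$. By \eqref{eq:Ea} and \eqref{eq:close}, the second term has mean square at most $7r^2\cdot16\delta_l$.

The total is at most $128r^2\delta_l=1/K$. By independence over $l$, the mean square distance from $\Xi^+$ to
\[
K^{-1/2}\sum_{l\in\cS_j}Z_lE_Rw_l^+=\sum_{s\in\cI}S_{j,s}\Pi_sE_Rv
\]
is at most $1/K$. The last vector has norm at most $\max_{s\in\cI}|S_{j,s}|\,\|\Pi v\|$. Adding the three parts and comparing Gaussian moments proves the lemma.
\end{proof}

\subsection{The uncorrupted distribution}

Define the events
\[
\cG_j=\Big\{\max_s|S_{j,s}|\le k\Big\},\qquad\cG=\Big\{\prod_{j\in I_J}|S_j|\le\frac1{10}\Big\}\cap\bigcap_{j\in I_J}\cG_j .
\]
The maximal inequality for Gaussian random walks, Markov's inequality and the choice of $k$ give $\Pr(\cG)\ge1-\eta$. In the unsatisfiable case $\Pr(\cG)=1$. Let $\Sigma_\cG$ be the covariance of $X$ given $\cG$.

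\begin{proposition}\label{prop:clean}
For a $c$-rigid system, the law of $X$ given $\cG$ belongs to $\cP_1$, and $\|\Sigma_\cG\|\le2.02$. If the system is satisfiable, then $\|\Sigma-\Sigma_\cG\|\ge0.98$.
\end{proposition}

\begin{proof}
The conditional law is centered, and $I\preceq\Sigma_\cG\preceq(1+1/0.99)I$. For the moments, by \eqref{eq:mixture} it suffices to prove that every unit $v\in W$ satisfies
\begin{equation}\label{eq:goal}
\|\mathbf 1_\cG\,Q^{1/2}v\|_{L_q}\le\sqrt q\qquad\text{for all }q\ge2 ,
\end{equation}
because $\sqrt{q(1+q/0.99)}\le2q$.

\emph{High moments.} Fix $J$ and apply the operators $Q_j^{1/2}$, $j\in I_J$, one at a time. We have $\|Q_j^{1/2}w\|\le\min\{\sqrt{\Lambda_j}\|w\|,\|L_jw\|\}$. Lemma \ref{lem:probe} with $\Pi=I$ bounds the left side of \eqref{eq:goal}, conditionally on $J$, by
\[
\prod_{j\in I_J}\min\Big\{\sqrt{\Lambda_j},\ k+1+C_1\sqrt{q/K_j}\Big\}.
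\]
For $q_0<q\le K_1$ this is at most $\lambda^k\le\sqrt q$. Suppose that $K_j<q\le K_{j+1}$, where $K_{L+1}=\infty$. Use the first bound for the probes before $j$ and the second for the others. The product is then at most
\[
\lambda^k\sqrt{\Lambda_1\cdots\Lambda_{j-1}\,q/K_j}\le\lambda^k\sqrt{q/K_0}\le\sqrt q .
\]

\emph{Low moments.} Let $q\le q_0$. Fix $J$, write $I_J=\{j_1,\dots,j_k\}$, and put $v_0=v$ and $v_i=L_{j_i}v_{i-1}$. Then $\|Q^{1/2}v\|\le\|v_k\|$. Lemma \ref{lem:probe} with $\Pi=I$ shows that $v_i$, restricted to $\cG_{j_1}\cap\dots\cap\cG_{j_i}$, has $L_q$ norm at most $\lambda^i$. For a general $\Pi$, let $a_i$ be the coefficient of $\|\Pi v\|$ in that lemma for the probe $j_i$. On $\cG$ we have $a_i\le\lambda$, and iterating the lemma gives
\[
\|\Pi v_k\|\le a_1\cdots a_k\|\Pi v\|+\mathcal E',\qquad\|\mathbf 1_\cG\,\mathcal E'\|_{L_q}\le k\lambda^{k-1}C_1\sqrt{q_0/K_0}\le\frac1{30}.
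\]

Write $I=\Pi_J^-+\Pi_J^0+\Pi_J^+$, according to whether $s$ lies below, inside or above the interval $\bigcup_{j\in I_J}\cS_j$. On $\cG$, the product $a_1\cdots a_k$ is at most $1$ for $\Pi_J^-$, at most $\lambda^k$ for $\Pi_J^0$, and at most $1/10$ for $\Pi_J^+$. The projections $\Pi_1^0,\dots,\Pi_T^0$ are mutually orthogonal, so $\sum_{t=1}^T\|\Pi_t^0v\|^q\le1$. Taking the $L_q$ norm over $J$ as well, we obtain
\[
\|\mathbf 1_\cG\,Q^{1/2}v\|_{L_q}\le1+\lambda^kT^{-1/q}+\frac1{10}+\frac3{30}\le1.3\le\sqrt q .
\]
This proves \eqref{eq:goal}.

\emph{The change in covariance.} Let the system be satisfiable, and put $\psi=\psi_{x^*}\in W$ and $\psi_j=u^{\otimes(m+R_j)}$. Then $L_j\psi_j=S_j\Theta u^{\otimes m}$. On $\cG$ we have $\psi^\T Q\psi\le\prod_{j\in I_J}S_j^2\le1/100$, so $\psi^\T\Sigma_\cG\psi\le1.01$.

It remains to show that the truncation at $\Lambda_j$ has little effect on $\psi$. Let $P_s$ be the projection onto $\Sym^s$, and write $R=R_j$. We have
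\[
L_j^\T L_j\psi_j=S_j\,P_{m+R}(h\otimes\Theta^2u^{\otimes m}),\qquad h=K_j^{-1/2}\sum_{l\in\cS_j}g_l\otimes\hat e^{\otimes(R-r_l)} .
\]
The Gaussian tensor $h$ has covariance at most $8^RI$. The partial trace of $P_{s+1}$ over one position equals $\frac{8N+s}{s+1}P_s$, and this factor is at most $9/\mu$ for $s\ge m$. Hence $\E\|P_{m+R}(h\otimes w)\|^2\le(72/\mu)^R\|w\|^2$ for $w\in\Sym^m$. By the Cauchy--Schwarz inequality and Gaussian fourth moments,
\[
\E\|L_j^\T L_j\psi_j\|^2\le3(72/\mu)^R=\Lambda_j/(200k).
\]
Since $\min\{t,\Lambda\}\ge t-t^2/\Lambda$, for large $N$ we get
\[
\E\,\psi_j^\T Q_j\psi_j\ge\|\Theta u^{\otimes m}\|^2-\frac1{200k}\ge1-\frac1{100k}.
\]
By independence, $\psi^\T\Sigma\psi\ge1+(1-1/(100k))^k\ge1.99$.
\end{proof}

\subsection{Completing the reduction}

Suppose that an estimator as in Theorem \ref{thm:est} exists. Let $c_0,\varepsilon_0$ be the constants of Gap-ETH, and apply Lemma \ref{lem:isolate} with $\gamma_0=c_0/4$. This fixes $c$ and $\Delta$. For large $N$,
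\[
\log d\lesssim L\mu\log(1/\mu)N ,
\]
and $L$ does not depend on $\mu$. We choose $\mu$ so small that the following test, which takes time polynomial in $d$, runs in time $2^{c_0n/4}$.

Run the estimator on samples of $X$ to obtain $\widehat\Sigma$. The fourth moments of the marginals of $X$ are bounded in terms of $k$. By Chebyshev's inequality in the Frobenius norm, the sample covariance $\overline\Sigma$ of $C(k)d^2$ further samples satisfies $\|\overline\Sigma-\Sigma\|\le0.05$ with probability $0.99$. Answer ``satisfiable'' if $\|\widehat\Sigma-\overline\Sigma\|>0.48$.

If the system is rigid and unsatisfiable, then $X\in\cP_1$ by Proposition \ref{prop:clean}. With probability at least $0.65$,
\[
\|\widehat\Sigma-\overline\Sigma\|\le2/5+0.05<0.48 .
\]
If it is rigid and satisfiable, the law of $X$ is an $\eta$-contamination of its law given $\cG$, which belongs to $\cP_1$. With probability at least $0.65$,
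\[
\|\widehat\Sigma-\overline\Sigma\|\ge0.98-2.02/5-0.05>0.48 .
\]
A majority over $O(n)$ runs is therefore correct on each rigid system with probability $1-2^{-n}$.

Given a formula, generate $n2^{\gamma_0n}$ independent systems by Lemma \ref{lem:isolate}, and accept if any majority answers ``satisfiable''. This solves the gap problem with probability $1-o(1)$ in time $2^{c_0n/2}\operatorname{poly}(n)$, contradicting Gap-ETH. \qed

\section{Optimality}\label{sec:opt}

The tail exponent in Theorem \ref{thm:cert} cannot be improved. By \cite{DHPT}, there is an absolute constant $C$ such that $(Cq)^{q/2}\|v\|^q-\E\langle X,v\rangle^q$ is a sum of squares for every $X\in\cP_2$ and every even $q$. So part (a) fails at $\alpha=2$, already in degree four.

Part (b) also fails at $\alpha=2$ when $\eta$ is small. In case (ii), the Cauchy--Schwarz inequality gives $\E\langle X,v\rangle^4\ge0.64/\eta$. In both cases, the bound on the eighth moments allows the fourth moment tensor to be estimated in the Frobenius norm from polynomially many samples. A semidefinite program that searches for a degree-four certificate then separates case (ii) from $\cP_2$. The same samples separate case (ii) from $\cP_\alpha$ for $\alpha<2$ if running time is ignored, so the obstruction in part (b) is purely computational.

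The error in Theorem \ref{thm:est} is optimal up to an absolute factor. The estimator $\widehat\Sigma=\frac32I$, which ignores the data, has error at most $\|\Sigma\|/2$ on $\cP_1$. Under Gap-ETH, no polynomial-time estimator improves this guarantee by a factor $5/2$, although \eqref{eq:AZ} gives an error that vanishes with $\eta$. On $\cP_2$, vanishing error is attainable in polynomial time \cite{DHPT,KSS}. The threshold for estimation thus lies between the exponential and Gaussian tail exponents, and its exact location remains open.

{\footnotesize
\begin{thebibliography}{99}

\bibitem{ABDFS} S.~Aaronson, S.~Beigi, A.~Drucker, B.~Fefferman, and P.~Shor. The power of unentanglement. \emph{Theory of Computing}, 5:1--42, 2009.

\bibitem{AZ} P.~Abdalla and N.~Zhivotovskiy. Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails. \emph{Journal of the European Mathematical Society}, 28(4):1809--1847, 2026.

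\bibitem{BBHKSZ} B.~Barak, F.~Brand\~ao, A.~Harrow, J.~Kelner, D.~Steurer, and Y.~Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. In \emph{STOC}, 2012.

\bibitem{CIKP} C.~Calabro, R.~Impagliazzo, V.~Kabanets, and R.~Paturi. The complexity of Unique $k$-SAT: an isolation lemma for $k$-CNFs. \emph{Journal of Computer and System Sciences}, 74(3), 2008.

\bibitem{CD} J.~Chen and A.~Drucker. Short multi-prover quantum proofs for SAT without entangled measurements. arXiv:1011.0716, 2010.

\bibitem{CGR} M.~Chen, C.~Gao, and Z.~Ren. Robust covariance and scatter matrix estimation under Huber's contamination model. \emph{The Annals of Statistics}, 46(5):1932--1960, 2018.

\bibitem{CHKRT} Y.~Cherapanamjeri, S.~B. Hopkins, T.~Kathuria, P.~Raghavendra, and N.~Tripuraneni. Algorithms for heavy-tailed statistics: regression, covariance estimation, and beyond. In \emph{STOC}, 2020.

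\bibitem{DHPT} I.~Diakonikolas, S.~B. Hopkins, A.~Pensia, and S.~Tiegel. SoS certifiability of subgaussian distributions and its algorithmic applications. In \emph{STOC}, 2025. arXiv:2410.21194.

\bibitem{DKKLMS} I.~Diakonikolas, G.~Kamath, D.~Kane, J.~Li, A.~Moitra, and A.~Stewart. Robust estimators in high dimensions without the computational intractability. In \emph{FOCS}, 2016.

\bibitem{DKS} I.~Diakonikolas, D.~Kane, and A.~Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. In \emph{FOCS}, 2017.

\bibitem{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{Journal of the ACM}, 54(3), 2007.

\bibitem{Din16} I.~Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC TR16-128, 2016.

\bibitem{Gri} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoretical Computer Science}, 259:613--622, 2001.

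\bibitem{HM} A.~Harrow and A.~Montanaro. Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{Journal of the ACM}, 60(1), 2013.

\bibitem{HNW} A.~Harrow, A.~Natarajan, and X.~Wu. Limitations of semidefinite programs for separable states and entangled games. \emph{Communications in Mathematical Physics}, 366, 2019.

\bibitem{HL} S.~B. Hopkins and J.~Li. How hard is robust mean estimation? In \emph{COLT}, 2019. arXiv:1903.07870.

\bibitem{HT} S.~B. Hopkins and S.~Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303, 2026.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{Journal of Computer and System Sciences}, 63(4):512--530, 2001.

\bibitem{Jan} S.~Janson. On hypercontractivity for multipliers on orthogonal polynomials. \emph{Arkiv f\"or Matematik}, 21:97--110, 1983.

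\bibitem{KSS} P.~K. Kothari, J.~Steinhardt, and D.~Steurer. Robust moment estimation and improved clustering via sum of squares. In \emph{STOC}, 2018.

\bibitem{LRV} K.~A. Lai, A.~B. Rao, and S.~Vempala. Agnostic estimation of mean and covariance. In \emph{FOCS}, 2016.

\bibitem{MR} P.~Manurangsi and P.~Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. In \emph{ICALP}, 2017.

\bibitem{MZ} S.~Mendelson and N.~Zhivotovskiy. Robust covariance estimation under $L_4$--$L_2$ norm equivalence. \emph{The Annals of Statistics}, 48(3):1648--1664, 2020.

\bibitem{OR} R.~I. Oliveira and Z.~F. Rico. Improved covariance estimation: optimal robustness and sub-Gaussian guarantees under heavy tails. \emph{The Annals of Statistics}, 52(5), 2024.

\bibitem{PY} C.~Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{Journal of Computer and System Sciences}, 43(3):425--440, 1991.

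\bibitem{Sch} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem{SS} M.~Sipser and D.~Spielman. Expander codes. \emph{IEEE Transactions on Information Theory}, 42(6):1710--1722, 1996.

\bibitem{Sto} A.~Storozhenko. On the SoS certifiability of log-concave distributions. arXiv:2609.30105, 2026.

\bibitem{VV} L.~Valiant and V.~Vazirani. NP is as easy as detecting unique solutions. \emph{Theoretical Computer Science}, 47:85--93, 1986.

\end{thebibliography}
}
\end{document}
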